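\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\bV}{\mathbf V}
\newcommand{\bT}{\mathbf T}
\newcommand{\bI}{\mathbf I}
\newcommand{\bP}{\mathbf P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\fI}{\mathfrak I}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fe}{\mathfrak e}
\newcommand{\dia}[1]{\langle #1\rangle}
\newcommand{\crit}{\mathrm{crit}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\unr}{unr}
\DeclareMathOperator{\Hom}{Hom}
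\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ig}{Ig}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Pic}{Pic}

\title[Companion forms and ramification modulo prime powers]{Companion forms and ramification of the eigencurve modulo prime powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an integral form of the theorem of Breuil--Emerton and Bergdall on ordinary newforms that are split at $p$. For every $n$, the local Galois representation is abelian modulo $\varpi^n$ if and only if the form has a companion modulo $\varpi^n$, if and only if the normalized derivative of the weight at its critical slope point vanishes modulo $\varpi^n$. No hypothesis is made on the prime, the tame level or the residual representation.
\end{abstract}

\maketitle

\section{Introduction}

By theorems of Breuil and Emerton \cite{BE} and of Bergdall \cite{Ber}, three properties of a $p$-ordinary newform coincide: its Galois representation splits at $p$, it has an overconvergent companion, and the eigencurve is ramified over weight space at its critical slope point. Each property says that some quantity is zero. We show that the three quantities have the same $p$-adic valuation. The result interpolates between the theorem in characteristic zero and the theorem of Gross modulo $p$. We first state it, and then compare it with earlier work and outline the proof.

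Let $p$ be any prime. Let $f=\sum a_j(f)q^j$ be a normalized cuspidal newform of weight $k\ge2$ and level $\Gamma_1(Np^r)$, where $p\nmid N$. Factor its nebentypus as $\epsilon_p\epsilon^p$, into the parts at $p$ and away from $p$. Assume that $a_p(f)$ is a $p$-adic unit, and let $f_\alpha$ be the associated $U_p$-eigenform with unit eigenvalue $\alpha$. Its coefficients lie in the ring of integers $\cO$ of a finite extension $L/\Q_p$, with uniformizer $\varpi$.

Let $T_f$ be the $f_\alpha$-eigenspace in the $p$-adic completion of $\varinjlim_m H^1(X_1(Np^m)_{\bar\Q},\cO(1))$. By Hida theory it is a lattice in the representation $\rho_f$ in which an arithmetic Frobenius at $\ell\nmid Np$ has trace $a_\ell(f)$. If $\rho_f$ is residually irreducible, it is the only stable lattice up to scaling. In a suitable basis $z_1,z_2$ of $T_f$ the group $G_p=\Gal(\bar\Q_p/\Q_p)$ acts by
\[
\unr(\alpha)\otimes\begin{pmatrix}\psi&b\\0&1\end{pmatrix},\qquad
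\psi=\chi_p^{k-1}\,\epsilon_p(\chi_p)\,\unr(\epsilon^p(p)\alpha^{-2}).
\]
Here $\chi_p$ is the cyclotomic character and $\unr(u)$ is the unramified character sending arithmetic Frobenius to $u$. We write $H=\Gal(\bar\Q_p/\Q_p^{\mathrm{ab}})$.

Let $\bV\subset\Z_p[[q]]$ be Katz's ring of $p$-adic modular forms (divided congruences) of tame level $N$ \cite{Kat}, and put
\[
f^*=\sum_{i\ge0}\ \sum_{p\nmid j}\Bigl(\frac{\epsilon^p(p)}{\alpha}\Bigr)^{i}\,\frac{a_j(f)}{\epsilon_p(j)\,j^{k-1}}\;q^{p^ij}\in\cO[[q]].
\]
We say that $f$ \emph{has a companion modulo $\varpi^n$} if the reduction of $f^*$ lies in $\bV\otimes\cO/\varpi^n$. It is then an ordinary eigenform of weight $2-k$, at least modulo constants (Remark \ref{rem:weight}).

Now suppose that $\epsilon_p$ has conductor $p^r$. This excludes only the weight two forms that are Steinberg at $p$. With $\theta=q\,d/dq$, the series $\tilde f=\theta^{k-1}f^*$ is a classical eigenform of slope $k-1$. It defines the point $x_{f,\crit}$ of \cite{Ber} on the eigencurve $\kappa:\mathcal C\to\mathcal W$ of tame level $N$. We compute $d\kappa$ in the logarithmic coordinate on $\mathcal W$, whose value at an integer weight is that integer.

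The Galois representation at $x_{f,\crit}$ is a twist of $\rho_f$, so a tangent vector $v$ at this point gives a first order deformation of $\rho_f$. On $H$, the lower left entry of the deformation is a homomorphism $c_v:H\to L$. It measures how fast $v$ leaves the ordinary locus. Call $v$ \emph{primitive} if $c_v(H)$ generates the $\cO$-module $\cO$. We will see that a primitive vector exists and is unique up to $\cO^\times$. Finally, for a character $\delta$ of $G_p$ let $\fa(\delta)\subset\cO$ be the ideal generated by the values of $\delta-\chi_p$, and set
\[
\fe_f=\begin{cases}p\,\fa(\psi^{-1})&\text{if }(k,r)=(2,0),\\
(k-1)\,p^{\max(r,1)}\,\fa(\psi)\,\fa(\psi^{-1})&\text{otherwise.}\end{cases}
\]
This ideal is non-zero. It is generated by $(k-1)p^{\max(r,1)}$ unless $\psi\equiv\chi_p^{\pm1}\bmod\varpi$.

\begin{theorem}\label{thm:main}
Let $f$ be a $p$-ordinary newform of weight $k\geq 2$ and let $1\le n\le\infty$, with $\varpi^\infty=0$. The following are equivalent, the last being omitted if $f$ is Steinberg at $p$:
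\begin{enumerate}[\upshape(a)]
\item $G_p$ acts on $T_f/\varpi^n$ through an abelian group;
\item $f$ has a companion modulo $\varpi^n$;
\item $\kappa$ is ramified modulo $\varpi^n$ at $x_{f,\crit}$, in the sense that $\fe_f\,d\kappa(v)\subset\varpi^n\cO$ for a primitive tangent vector $v$.
\end{enumerate}
\end{theorem}

For $n=\infty$, condition (a) says that $\rho_f$ splits at $p$, and we have the theorems of \cite{BE,Ber}. If $\psi\not\equiv1\bmod\varpi$, then (a) says that $T_f/\varpi^n$ splits at $p$. If $\psi\equiv1\bmod\varpi$, then $f^*\equiv f_\alpha\bmod\varpi$ whether or not $T_f/\varpi$ splits. This is why the uniform statement has ``abelian'' in place of ``split''.

Let $n(f)\in\{0,1,\dots,\infty\}$ be the largest $n$ for which (a) holds. A form that is nearly split can only lie in a small Coleman family.

\begin{corollary}\label{cor:radius}
Suppose that $T_f/\varpi$ is absolutely irreducible and that $f$ is not Steinberg at $p$. If $\kappa$ has a section through $x_{f,\crit}$ over the disc of weights $|s-k|\le|\lambda|$, where $\lambda\in L^\times$, then $\fe_f\lambda\subset\varpi^{n(f)}\cO$.
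\end{corollary}

For example, let $f$ come from an elliptic curve $E/\Q$ with good ordinary reduction at $p\ge5$ and irreducible $E[p]$. If $q_E$ is the Serre--Tate parameter, then $n(f)=v_p(q_E-1)-1$. So the critical slope family has radius at most $p^2|q_E-1|$.

We turn to earlier work. For $n=1$ and irreducible residual representation, the equivalence of (a) and (b) is due to Gross \cite{Gro} and Coleman--Voloch \cite{CV}. For $n=\infty$ it is due to Breuil and Emerton, after partial results of Ghate \cite{Gha}. Bergdall added the condition on $\kappa$. The case $n=\infty$ has since been extended to Hilbert modular forms by Hsu \cite{Hsu}, and companion points on definite unitary eigenvarieties were constructed by Breuil, Hellmann and Schraen \cite{BHS}.

For $1<n<\infty$, the results known to us rest on modularity lifting. Adibhatla and Manoharmayum \cite{AM} construct companions modulo $p^n$ for odd $p$ and large residual image. Castella and Wang-Erickson \cite{CW1,CW2} study the integral structure of the split locus in a Hida family through $R=\bT$ theorems, again with conditions on the residual representation. Theorem \ref{thm:main} allows $p=2$, reducible residual representations and $\psi\equiv1$. We know of no earlier version of (c) for finite $n$. The theorem does not decide the conjecture of Coleman and Greenberg that $n(f)=\infty$ only for CM forms.

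The proof has three steps.
\begin{enumerate}[(1)]
\item We attach a $p$-adic modular form $F_z$ to every ordinary torsion class $z$ on $Y_1(Np^m)$. We show that $z$ is defined over $\Q_p^{\mathrm{ab}}$ exactly when $F_z$ has a companion (Theorem \ref{thm:torsion}). The key point is that the companion series is a logarithm, in the sense of Coleman power series, of the expansion of $z$ at the cusp $0$. No eigenforms or weights appear in this step.
\item We show that $f_\alpha$ is, up to a unit, of the form $F_z$ with $z\in T_f$.
\item We express $d\kappa(v)$ as a product of the classes $b$ and $c_v$, and find its valuation from an explicit reciprocity law.
\end{enumerate}

Several of the tools are borrowed. Passing from torsion points to logarithmic differentials on Igusa curves is the method of \cite{Gro,CV,Oht}. Measures built from expansions at ordinary points occur in reciprocity laws for Heegner points, as in \cite{Cas}. The proof of Proposition \ref{prop:kernel} adapts Buzzard's analytic continuation \cite{Buz}. The identity in Proposition \ref{prop:derivative} is the first order, rank two form of the local model of \cite{BHS}. Only step (3) uses Bergdall's theorem, and it also uses the vanishing of adjoint Selmer groups \cite{NT}.

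\section{Proof of Theorem}

\subsection{The Hida tower and construction of $F_z$}

Let $W=W(\bar\F_p)$, with Frobenius $\sigma$. Let $K^0=W[1/p]$ and let $C$ be an algebraic closure of $K^0$. Fix compatible primitive $p^m$-th roots of unity $\zeta_m$, and use them to trivialize Tate twists as groups. A subscript $\infty$ on a field means that all the $\zeta_m$ are adjoined. Thus $H=\Gal(C/K^0_\infty)$.

For $m\ge3$ let $Y_m/\Q$ be the curve classifying pairs $(E,\iota:\mu_{Np^m}\hookrightarrow E)$, and let $X_m$ be its compactification. For $a\in\Z_p^\times$, the operator $\dia a$ is pullback under multiplication of the $p$-part of $\iota$ by $a$. The operator $S$ is pullback under multiplication of the $N$-part by $p$. We write $U=U_p$, so that $(Uz)(E,\iota)=\sum_D z(E/D,\iota)$, with $D$ running over the subgroups of order $p$ other than $\iota(\mu_p)$. With $e$ the ordinary projector, put
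\[
P_m=eH^1(X_{m,C},\Z_p(1))\ \subset\ M_m=eH^1(Y_{m,C},\Z_p(1)).
\]

The locus where $\iota(\mu_{p^m})$ is the multiplicative part of $E[p^m]$ is the generic fibre of a smooth affine formal curve $\fI_m$ over $W$. Its special fibre is the irreducible Igusa curve $\Ig_m$, cusps included. The ring $\bV_W=\bV\hat\otimes W$ is the completed union of the rings $\cO(\fI_m)$. In particular $\bV_W/p$ is a normal subring of $\bar\F_p[[q]]$. The ring $\bV_W$ is stable under $V:q\mapsto q^p$ and under twisting of $q$-expansions by functions on $\Z/p^m$. We let operators act on $F\in\bV_W$ through the differential $F\,dq/q$. Hence $\dia af_\alpha=a^{k-2}\epsilon_p(a)f_\alpha$ and $Sf_\alpha=\epsilon^p(p)f_\alpha$.

Define the norm $\cN$ on power series by $(\cN u)(q^p)=\prod_{\zeta^p=1}u(\zeta q)$. Let $\mathcal U$ be the group of $u\in1+qW[[q]]$ with $\cN u=u^\sigma$.

\begin{lemma}\label{lem:expansion}
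For $z\in M_m$ there are unique $a_0\in\Z_p$ and $u_z\in\mathcal U$ such that the pullback of $z$ to the Tate curve over $W((q))\otimes_WC$ is the Kummer class of $q^{a_0}u_z$. We have $u_{Uz}=u_z^\sigma$. The series
\[
F_z=a_0+\theta\log u_z
\]
lies in $\bV_W$, and $z\mapsto F_z$ commutes with the Hecke operators, the diamond operators and $G_p$. If $z\in P_m$, then $F_z$ is a cusp form of weight two on $X_m$.
\end{lemma}

\begin{proof}
Let $W'$ run over the rings of integers of the finite extensions of $K^0$, with maximal ideals $\mathfrak m'$. The rings $W'[[q]]$ are factorial, so modulo $p^n$ the pullback is the class of $q^{a_0}u$ with $u\in1+qW'[[q]]$. The operator $U$ acts on $u$ as $\cN$.

For $\lambda\in\mathfrak m'$, the norm sends $1+\lambda qW'[[q]]$ into $1+\lambda(\lambda,\zeta_1-1)qW'[[q]]$. Also $\cN u\equiv u^\sigma\bmod p$ for $u\in 1+qW[[q]]$. Iterating $\sigma^{-1}\cN$, as in \cite{Col1}, shows that reduction is a bijection $\mathcal U\to1+q\bar\F_p[[q]]$. Thus $\mathcal U$ is $p$-adically complete, and
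\[
1+qW'[[q]]=\mathcal U\times(1+q\mathfrak m'[[q]]).
\]
On the second factor $\cN$ is nilpotent modulo $p^n$-th powers. Since a power of $U$ fixes $z$ modulo $p^n$, the second component of $u$ is a $p^n$-th power. This gives $u_z$ and the formula for $u_{Uz}$.

Represent $z$ modulo $p^n$ by a rational function $\phi$ whose divisor on $Y_m$ is divisible by $p^n$. Scale $\phi$ to be a unit at the generic point of $\Ig_m$. Then $d\log\phi\bmod p^n$ is a section of $\Omega^1(\text{cusps})$ on $\fI_m\otimes W'/p^n$. It depends only on $z$, is compatible with all the operators, and has expansion $F_z\,dq/q$. For $z\in P_m$, the limit over $n$ of these differentials is the image of $z$ under the Hodge--Tate map \cite{Col2}, which is a regular differential on $X_m$.
\end{proof}

By \cite{Wil}, applied to the weight two newforms in $P_m$, there is a saturated Hecke submodule $M_m^0\subset P_m$ such that
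\begin{equation}\label{eq:action}
\text{$G_p$ acts on $M_m^0$ by $\chi_p\dia{\chi_p}\unr(SU^{-1})$, and on $M_m/M_m^0$ by $\unr(U)$.}
\end{equation}
To include the Eisenstein part here, note that it is rationally a direct summand spanned by Kummer classes of modular units, and that $z\mapsto F_z$ is injective on it. Inertia fixes every $F_z$, so $F_z=0$ and $u_z=1$ for $z\in M_m^0$.

Until the end of \S\ref{sec:zero}, fix $n<\infty$ and put $M=\varinjlim M_m/p^n$ and $M^0=\varinjlim M_m^0/p^n$. Let $\gamma=1+p^3$.

\begin{lemma}\label{lem:control}
The transition maps in $M$ are injective, and $\dia\gamma-1$ is surjective on $M$. The invariants of $\Z_p^\times$ in $M$ are $eH^1(\Gamma_1(N)\cap\Gamma_0(p),\mu_{p^n})$.
\end{lemma}

\begin{proof}
These are Hida's arguments. The operator $U$ acts as $p$ on $H^0$, so $e$ kills the outer terms of each inflation--restriction sequence in the tower. Also $U^{m-1}$ maps level $\Gamma_0(p^m)$ to level $\Gamma_0(p)$. This gives the first and last assertions. The tower over $Y_3$ is a $\Z_p$-cover of its quotient by $1+p^3\Z_p$, which is a limit of affine curves. By Hochschild--Serre, the cokernel of $\dia\gamma-1$ is a subquotient of the $H^2$ of that quotient, which is zero.
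\end{proof}

For an ordinary $F\in\bV_W/p^n$ we define
\[
F^\flat=\sum_{p\nmid j}j^{-1}a_j(\dia j^{-1}F)\,q^j,\qquad
F^*=\sum_{i\ge0}V^i(S^iU^{-i}F)^\flat .
\]
The series $F^\flat$ is a finite sum of twists, so it lies in $\bV_W/p^n$. The series $F^*$ is only a formal power series. Note that $(f_\alpha)^*=f^*$.

\begin{theorem}\label{thm:torsion}
A class $z\in M$ is fixed by $H$ if and only if $F_z^*\in\bV_W/p^n$.
\end{theorem}

The proof takes the next two subsections.

\subsection{Kummer theory of the cyclotomic tower}

Let $\Bbbk$ be an algebraically closed field of characteristic $p$ and let $K=W(\Bbbk)[1/p]$. For $t\in\Z_p^\times$ let $\gamma_t\in\Gal(K_\infty/K)$ be given by $\zeta_m\mapsto\zeta_m^t$. Let $\varphi$ be the $\sigma$-semilinear substitution $T\mapsto(1+T)^p-1$. A \emph{Coleman series} is a unit $g\in W(\Bbbk)[[T]]$ with
\[
\prod_{\zeta^p=1}g(\zeta(1+T)-1)=\varphi(g).
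\]
Put $\ev_m(g)=g^{\sigma^{-m}}(\zeta_m-1)$. The map $g\mapsto(\ev_m(g))_m$ identifies Coleman series with norm compatible systems of units (\cite{Col1}; see \cite{Win} for general perfect residue fields). The series $(1-\varphi/p)\log g$ is the Amice transform of a $W(\Bbbk)$-valued measure $\nu_g$ on $\Z_p^\times$.

\begin{lemma}\label{lem:L}
There is an isomorphism, functorial in $\Bbbk$,
\[
\cL:K_\infty^\times/p^n\ \xrightarrow{\ \sim\ }\ \mathrm{Cont}(\Z_p^\times,W(\Bbbk)/p^n)\big/\{\text{constants in }\Z/p^n\}
\]
such that $\cL(\ev_m(g))(a)=\nu_g(a+p^m\Z_p)$ and $\cL(\gamma_tx)(a)=\cL(x)(a/t)$.
\end{lemma}

\begin{proof}
Since $\Bbbk$ is algebraically closed, norms are surjective on units \cite[Ch.~V]{Se1}. So $\ev_m$ maps onto $W(\Bbbk)[\zeta_m]^\times$.

The map $g\mapsto\nu_g$ is also onto. Let $h$ be the Amice transform of a measure on $\Z_p^\times$, and solve $(1-\varphi/p)\ell=h$ for $\ell=\sum\ell_iT^i\in K[[T]]$. Then $\ell_0\in pW(\Bbbk)$, and we may take $\ell_1\in W(\Bbbk)$. There is a unit $g_0$ with $\log g_0=\ell_0$; for $p=2$ this uses that $x\mapsto x+x^2$ is onto $\Bbbk$. Put $g=g_0\exp(\ell-\ell_0)$. Then $g^p/\varphi(g)\in1+pW(\Bbbk)[[T]]$, and Dwork's induction on the coefficients shows that $g$ is integral. The two sides of the norm relation for $g$ are congruent modulo $p$ and have the same logarithm. So one of $\pm g$ is a Coleman series.

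Now let $g$ be any Coleman series, $\ell=\log g$ and $h=(1-\varphi/p)\ell$. Write $\ell[\zeta]$ for the value at $T=\zeta-1$. We have
\[
h[\zeta]=\ell[\zeta]-p^{-1}\sigma\ell[\zeta^p],\qquad \sum_{\xi^p=1}\ell[\xi\zeta]=\sigma\ell[\zeta^p].
\]
The unit $\ev_m(g)$ lies in $\Bbbk^\times\mu_{p^m}$ if and only if $\ell[\zeta_m]=0$. By the second relation, this means that $\ell$ vanishes on $\mu_{p^m}\smallsetminus\{1\}$ and that $\ell[1]=\lambda\in\Q_p$. By the first relation, the values of $h$ and of $\ell$ on $\mu_{p^m}$ determine each other. So the condition says that $h[\zeta]$ equals $(1-1/p)\lambda$, $-\lambda/p$ or $0$, according as $\zeta\in\mu_{p^m}$ has order $1$, $p$ or more. By Fourier inversion, this says that $\nu_g(a+p^m\Z_p)=\lambda/p^m$ for every unit $a$. We obtain isomorphisms
\[
W(\Bbbk)[\zeta_m]^\times/\Bbbk^\times\mu_{p^m}\ \simeq\ \mathrm{Maps}((\Z/p^m)^\times,W(\Bbbk))/\Z_p .
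\]
They have the stated equivariance, and hence are compatible with increasing $m$, by norm compatibility. Now pass to the limit and reduce modulo $p^n$. The groups $\Bbbk^\times$, $\mu_{p^\infty}$ and the value group of $K_\infty$ are $p$-divisible, so the left side becomes $K_\infty^\times/p^n$.
\end{proof}

\subsection{The cusp zero and companion forms}\label{sec:zero}

Take for $\Bbbk$ an algebraic closure of $\bar\F_p((q))$. Embed $W((q))$ in $W(\Bbbk)$ compatibly with Frobenius, so that $q$ is a Teichm\"uller element. Let $\Bbbk'\subset\Bbbk$ be the perfect closure of the fraction field of $\bV_W/p$. By functoriality of Witt vectors, $\bV_W$ lands in $W(\Bbbk')$. Put
\[
K'=W(\Bbbk')[1/p],\quad \Delta=\mathrm{Aut}(\Bbbk/\Bbbk'),\quad \Omega=K\otimes_{K^0}C,\quad \Omega'=K'\otimes_{K^0}C.
\]
Since $C/K^0$ is totally ramified, $\Omega$ and $\Omega'$ are fields. The group $\Delta\times H$ acts on $\Omega$, with $\Omega^\Delta=\Omega'$ and $\Omega^H=K_\infty$.

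Let $\mathbf o$ be the point of $Y_m$ given by $\mathrm{Tate}(q)$, with the standard embedding of $\mu_N$ and with $\iota(\zeta_m)=q^{1/p^m}$. These points are compatible as $m$ varies. Up to a diamond operator, $\mathbf o$ is the image of $\mathrm{Tate}(q^{1/p^m})$, with its standard level structure, under the Atkin--Lehner map $w_{p^m}$. So $\mathbf o$ is defined over $K'_\infty$. Pullback along it is an $H$-equivariant map
\[
y:M\longrightarrow\Omega'^\times/p^n.
\]

\begin{proposition}\label{prop:key}
For $z\in M$, the image of $y(z)$ in $\Omega^\times/p^n$ is the class of an element $\tilde y\in K_\infty^\times$ with
\[
\cL(\tilde y)(a)=(\dia{-a}F_z)^*.
\]
If $z\in M^0$, this image is trivial.
\end{proposition}

\begin{proof}
Lift $z$ to $M_m$ and compute over $W((q^{1/p^m}))\otimes C$. Powers of $q^{1/p^m}$ are $p^n$-th powers in $K$, so we discard them and work with series of constant term $1$.

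Evaluate $z=U^m(U^{-m}z)$ at $\mathbf o$. The sum is over the cyclic subgroups of order $p^m$ that do not contain $q^{1/p}$. Those containing $\mu_p$ together give the value of $U^{-1}z$ at $\mathrm{Tate}(q)/\mu_p=\mathrm{Tate}(q^p)$. This is $V\,y(SU^{-1}z)$. The others are generated by $\zeta_m^tq^{1/p^m}$ with $t\in(\Z/p^m)^\times$. For these the quotient is $\mathrm{Tate}(\zeta_m^tq^{1/p^m})$, and in it the point $q^{1/p^m}$ equals $\zeta_m^{-t}$. Therefore
\[
y(z)=V\,y(SU^{-1}z)\cdot\prod_t u_{\dia{-t}z}^{\sigma^{-m}}(\zeta_m^tq^{1/p^m}).
\]
This recursion determines $y$. Indeed, some power $(SU^{-1})^d$ is trivial on $M_m/p^n$, and $x\mapsto x/V^dx$ is an automorphism of the group of series of constant term $1$. Iterating, we find that $y(z)$ is the class of
\[
\tilde y=\prod_t\gamma_t\ev_m(g_t),\qquad g_t(T)=\prod_{i\ge0}u_{\dia{-t}S^iU^{-i}z}\bigl(q^{p^i}(1+T)\bigr).
\]
The infinite product converges in $W[[q]][[T]]$. Each factor is a Coleman series, because $\cN u=u^\sigma$ and $\sigma(q)=q^p$ in $W(\Bbbk)$. If $z\in M_m^0$, every factor is $1$.

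For $x\in M_m$ we have $\log u_x=\sum_{j\ge1} j^{-1}a_j(F_x)q^j$. The operator $1-\varphi/p$ removes from $\log u_x(q^{p^i}(1+T))$ the terms with $p\mid j$. Thus $\nu_{g_t}$ is the sum, over $i\ge0$ and $p\nmid j$, of the mass
\[
j^{-1}a_j(\dia{-t}S^iU^{-i}F_z)\,q^{p^ij}
\]
placed at $j$. By Lemma \ref{lem:L}, $\cL(\tilde y)(a)=\sum_t\nu_{g_t}(a/t+p^m\Z_p)$. The index $j$ contributes only for $t\equiv a/j$, and the sum is $(\dia{-a}F_z)^*$.
\end{proof}

\begin{lemma}\label{lem:AS}
For $z\in M$, the series $F_z^*$ lies in $\bV_W/p^n$ if and only if its image in $W(\Bbbk)/p^n$ is fixed by $\Delta$.
\end{lemma}

\begin{proof}
The invariants of $\Delta$ are $W(\Bbbk')/p^n$, so one direction is clear. Choose $d$ with $U^dz=S^dz=z$. Then $\sigma^d$ fixes the coefficients of $x=F_z^*$. Hence, in $W(\Bbbk)/p^n$,
\[
x-\sigma^dx=\sum_{i<d}V^i(S^iU^{-i}F_z)^\flat\in\bV_W/p^n .
\]
Any $x\in W(\Bbbk')/p^n$ with $x-\sigma^dx\in\bV_W/p^n$ lies in $\bV_W/p^n$. Indeed, its reduction is both separable and purely inseparable over the fraction field of $\bV_W/p$. It is also integral over this normal ring, so it lies in $\bV_W/p$. Subtract a lift, divide by $p$, and use induction on $n$.
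\end{proof}

Let $z\in M^0$. By Proposition \ref{prop:key}, $y(z)$ has a $p^n$-th root $\beta\in\Omega$. For $s\in\Delta$ put $y_s(z)=s\beta/\beta\in\mu_{p^n}$. This defines homomorphisms $y_s:M^0\to\Z/p^n$, and $y(z)=0$ if and only if all the $y_s(z)$ vanish.

\begin{proposition}\label{prop:kernel}
Let $z\in M^0$. Then $y(z)=0$ if and only if $z$ is fixed by $SU^{-2}$ and by all the $\dia a$.
\end{proposition}

\begin{proof}
Say $z\in M_m^0/p^n$. Over a finite extension of $K^0(\zeta_m)$, choose a semistable model $\cX$ of $X_m$ in which $\fI_m$ and $w_{p^m}\fI_m$ are open. Let $\cG$ be its dual graph. By \eqref{eq:action}, the Galois group of this field acts on $M_m^0$ by $\chi_p$. By \cite[Exp.~IX]{SGA} and Tate's full faithfulness theorem, $M_m^0$ therefore lies in the Tate module of the multiplicative part of $\Pic^0_\cX[p^\infty]$. This Tate module is $H^1_{\text{\'et}}(\cX,\Z_p)(1)$. So the classes in $M_m^0/p^n$ come from \'etale covers of $\cX$.

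These covers are trivial over $\fI_m$. Indeed, on $H^1(\Ig_m,\Z/p^n)$ pullback by the Frobenius map $V$ is bijective and $UV=p$, so $U$ is nilpotent there.

Call a class \emph{trivial at a point} of the Berkovich curve if it dies in the completed residue field. If a class is trivial at all $U$-translates of a point, then its image under $U$ is trivial at that point. If $\iota(\mu_p)$ is multiplicative, then all $U^m$-translates of $(E,\iota)$ lie in $\fI_m$. So every class in $M_m^0/p^n$ is trivial at such a point.

Suppose that $y(z)=0$. The point $\mathbf o$ specializes to the generic point of $w_{p^m}\Ig_m$, so the cover of this curve defined by $z$ splits over $\Bbbk'$. After increasing $m$, it is trivial. Hence $z$ belongs to the group $Z$ of classes in $M_m^0/p^n$ that are trivial at every non-supersingular point. The operator $U$ is bijective on $Z$.

Let $\Sigma$ be the set of points at which some element of $Z$ is non-trivial. It is finite, since it consists of generic points of components of the special fibre of $\cX$. Every point of $\Sigma$ has a $U$-translate in $\Sigma$. Let $\deg$ be the degree of a finite flat group scheme, normalized by $\deg E[p]=1$. At a supersingular point $E[p]$ is indecomposable. So for $D\ne\iota(\mu_p)$ the map $\iota(\mu_p)\times D\to E[p]$ of schematic closures is not an isomorphism, and
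\[
\deg\iota(\mu_p)<1-\deg D=\deg(E[p]/D).
\]
Thus $\deg\iota(\mu_p)$ is strictly larger at each translate, and $\Sigma$ must be empty.

It follows that $z$ comes from $eH^1(\cG,\Z_p)(1)$, the ordinary toric part of the Tate module. This group is torsion free. The newforms occurring in it are ordinary and have potentially multiplicative reduction, so they are Steinberg at $p$. For them $\epsilon_p=1$ and $a_p^2=\epsilon^p(p)$. This proves one direction.

Conversely, suppose that $z$ is fixed by $SU^{-2}$ and the $\dia a$. By Lemma \ref{lem:control} it is a class on $\Gamma_1(N)\cap\Gamma_0(p)$. Let $\pi_1$ be the forgetful map to level $N$, let $w$ be the Atkin--Lehner operator at $p$, and put $\pi_2^*=w\pi_1^*$. Then $w^2=S$ and $U+w=\pi_1^*\mathrm{Tr}$, where $(\mathrm{Tr}\,z)(E)=\sum_Dz(E/D,E[p]/D)$. Hence
\[
0=(U^2-w^2)z=(U+w)Uz-w(U+w)z=\pi_1^*\mathrm{Tr}\,Uz-\pi_2^*\mathrm{Tr}\,z .
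\]
Ihara's lemma applies to this relation. The kernel of $\pi_1^*-\pi_2^*$ is $\Hom(\Gamma,\Z/p^n)$, where $\Gamma$ is the congruence subgroup of type $\Gamma_1(N)$ in $\mathrm{SL}_2(\Z[1/p])$. By the congruence subgroup property \cite{Se2}, the profinite completion of $\Gamma$ is topologically generated by pro-$\ell$ groups with $\ell\ne p$. So the kernel is zero.

Thus $\mathrm{Tr}\,z=0$, which gives $z=-wS^{-1}Uz$. The point $w\mathbf o$ lifts to an $\Omega'$-point of $\fI_m$, where $S^{-1}Uz\in M^0$ is trivial. So $y(z)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torsion}]
For $x\in M$, the map $\tau\mapsto(\tau-1)x$ is a homomorphism $H\to M^0$, by \eqref{eq:action}. Kummer theory and Lemma \ref{lem:L}, for the field $\bar\F_p$, turn it into a function
\[
\Xi_x:\Z_p^\times\to W\otimes M^0,
\]
well defined up to constants in $1\otimes M^0$. We write $\equiv$ for equality up to such constants. Conjugation by $g\in G_p$ takes the homomorphism attached to $x$ to the one attached to $gx$. Apply this to inertia, and to a Frobenius element fixing the $\zeta_m$. By \eqref{eq:action} we get, as functions of $a$,
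\[
\Xi_x(ta)\equiv\dia t\,\Xi_x(a),\qquad(\sigma\otimes SU^{-2})\,\Xi_x(a)\equiv\Xi_x(a).
\]

By Lemma \ref{lem:control} we may write $z=(\dia\gamma-1)x$. The element
\[
B=\Xi_x(-\gamma)-\Xi_x(-1)\in W\otimes M^0
\]
is well defined and is fixed by $\sigma\otimes SU^{-2}$. Moreover
\[
\Xi_z(-a)\equiv\Xi_x(-\gamma a)-\Xi_x(-a)=\dia aB .
\]
So $H$ fixes $z$ if and only if $B$ is fixed by $\sigma\otimes1$ and all the $\dia a$. Equivalently, $B$ is fixed by $1\otimes SU^{-2}$ and all the $\dia a$. By Proposition \ref{prop:kernel}, this holds if and only if $(1\otimes y_s)B=0$ for all $s\in\Delta$.

We now compute $(1\otimes y_s)B$. By Proposition \ref{prop:key}, a representative of $y(x)$ in $\Omega'^\times$ can be written as $\tilde y\beta^{p^n}$ with $\beta\in\Omega^\times$. Here $\tilde y\beta^{p^n}$ is fixed by $\Delta$, and $\tilde y$ is fixed by $H$. For $s\in\Delta$ and $\tau\in H$, consider the root of unity $\beta^{(s-1)(\tau-1)}$. Since $\beta^{\tau-1}$ is a $p^n$-th root of $y((\tau-1)x)$, it equals $y_s((\tau-1)x)$. Since $\beta^{s-1}$ is a $p^n$-th root of $\tilde y^{1-s}$, it is also the value at $\tau$ of the Kummer character of $\tilde y^{1-s}$. Applying $\cL$, which is functorial in the residue field, gives
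\[
(1\otimes y_s)\,\Xi_x(a)\equiv(1-s)(\dia{-a}F_x)^*.
\]
Subtracting the values at $a=-\gamma$ and $a=-1$, we obtain
\[
(1\otimes y_s)B=(1-s)F_z^*.
\]
The theorem now follows from Lemma \ref{lem:AS}.
\end{proof}

\subsection{The lattice $T_f$}

Let $\mathcal S_m$ be the module of ordinary weight two cusp forms on $X_m$ with $q$-expansion in $W[[q]]$. Let $\bT_m$ be the ordinary Hecke algebra over $\Z_p$ generated by all the $T_j$. The coefficient $a_1$ identifies $\mathcal S_m$ with $\Hom(\bT_m,W)$. The next lemma is a form of Ohta's integral Eichler--Shimura theorem (\cite{Oht}; see also \cite{Cai}). We give a proof that covers all primes.

\begin{lemma}\label{lem:ES}
The forms $F_z$ with $z\in P_m$ span $\mathcal S_m$ over $W$.
\end{lemma}

\begin{proof}
The Cartier operator acts on $\mathcal S_m/p$ as $\sigma^{-1}U$, which is bijective. So its fixed vectors span $\mathcal S_m/p$. A fixed vector is $d\log\bar\phi$, where $\bar\phi$ is a function whose divisor on $\Ig_m$ is divisible by $p$. Let $J$ be the Jacobian of $X_m$. It suffices to find a point of $J[p]$ whose Kummer function reduces to $\bar\phi$ up to $p$-th powers, for we may then apply $e$.

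Take $\cX$ as above, with smooth components, and such that the supersingular points of the component $\overline{\Ig}_m$ are nodes. The graph $\cG$ stays connected when this vertex is removed. This is because all the components of the Katz--Mazur model pass through every supersingular point \cite[13.11]{KM}. Hence the orders of $\bar\phi$ at the supersingular points, whose sum is zero modulo $p$, extend to a cycle in $H_1(\cG,\F_p)$.

Taking orders at the nodes of the reductions of a Kummer function defines a map $J[p]\to H_1(\cG,\F_p)$. A point of its kernel extends to a $p$-torsion line bundle on $\cX$, after enlarging the base. The group of such line bundles has index $\#H_1(\cG,\F_p)$ in $J[p]$ \cite[Exp.~IX]{SGA}. So the map is onto.

We may therefore assume that the divisor of $\bar\phi$ on $\overline{\Ig}_m$ is $p$ times a divisor. The class of that divisor is a $p$-torsion point of the Jacobian of $\overline{\Ig}_m$. It lifts to $\Pic^0_\cX[p]$, because $\Pic^0_\cX$ is semiabelian.
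\end{proof}

The map $z\mapsto F_z$ extends by continuity to $T_f$. For $z\in T_f$ we have $F_z=a_1(F_z)f_\alpha$, with $a_1(F_z)\in(W\otimes\cO)^{\sigma=\alpha}$. This last module is free of rank one over $\cO$, generated by a unit of $W\otimes\cO$.

\begin{proposition}\label{prop:unit}
We have $F_{z_1}=0$, and $F_{z_2}=\omega f_\alpha$ for a unit $\omega$ of $W\otimes\cO$.
\end{proposition}

\begin{proof}
Inertia acts non-trivially on $z_1$, so $F_{z_1}=0$. It remains to show that $a_1(F_{z_2})$ is a unit.

Let $\bT=\varprojlim\bT_m$ and $\bP=\varprojlim\Hom(P_m,\Z_p)$, so that $T_f=\Hom_\bT(\bP,\cO)$. The transition maps are onto, by Lemma \ref{lem:control}. We use the following facts from Hida theory \cite{Hi1,Hi2,Wil}. The module $\bP$ is finite over $\bT$. The prime $\mathfrak p$ of $f_\alpha$ lies on a unique irreducible component $\operatorname{Spec}\bI$ of $\operatorname{Spec}\bT$. The weight two points of $\bI$ are Zariski dense and have tame conductor $N$. At each of them, and at $\mathfrak p$, the ring $\bT$ is regular and $\bP$ is free of rank two.

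We may thus choose an alternating $\bT$-bilinear map $D:\bP\times\bP\to\bI$ that is perfect at $\mathfrak p$. A subscript $W$ will denote completed extension of scalars. Let $h_0\in\bP_W$ be the functional $z\mapsto a_1(F_z)$. We claim that
\begin{equation}\label{eq:D}
D(\bP,\bP)\subset D(h_0,\bP_W).
\end{equation}

The pairing $(x,x')=x\cup w_{Np^m}x'$ on $P_m$ is perfect and skew, and $\bT_m$ is self-adjoint for it. Let $h_1,h_2\in\bP$. Let $x_0,x_1,x_2\in W\otimes P_m$ correspond to $h_0,h_1,h_2$ under the pairing. By Lemma \ref{lem:ES} there is $x_3\in W\otimes P_m$ with
\[
(x_1,tx_2)=a_1(tF_{x_3})=(x_0,tx_3)\qquad\text{for all }t\in\bT_m.
\]
Lift $x_3$ to $h_3\in\bP_W$. The fibre of $\bP$ at a weight two point of $\bI$ of level dividing $Np^m$ is a plane on which the pairing is non-degenerate. So $h_1\wedge h_2=h_0\wedge h_3$ there. Therefore
\[
D(h_1,h_2)\in D(h_0,\bP_W)+\mathfrak q_m\bI_W,
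\]
where $\mathfrak q_m$ is the intersection of the primes of these points. The ideals $\mathfrak q_m$ decrease and have zero intersection, so they tend to zero by Chevalley's lemma. Since ideals of $\bI_W$ are closed, \eqref{eq:D} follows.

At $\mathfrak p$, the form $D$ specializes to a non-zero multiple of $z_1\wedge z_2$. Since $z_1,z_2$ is a basis of $\Hom_\bT(\bP,\cO)$, the values of $z_1\wedge z_2$ on $\bP\times\bP$ generate $\cO$. By \eqref{eq:D}, the elements $z_1(h_0)=0$ and $z_2(h_0)=a_1(F_{z_2})$ generate the unit ideal of $W\otimes\cO$.
\end{proof}

\subsection{The derivative of the weight}

In the next two propositions $f$ is not Steinberg at $p$. Then $\psi^{\pm1}\notin\{1,\chi_p\}$, so the spaces $H^1(G_p,L(\psi^{\pm1}))$ are lines. The Bloch--Kato maps $\log$ and $\exp^*$ identify them with the mutually dual lines $D_\dR(\psi)$ and $D_\dR(\psi^{-1})$.

Write $x=x_{f,\crit}$, and let $\rho_x$ be the twist of $\rho_f$ attached to $x$ in \cite{Ber}. We recall three facts from \cite[\S2]{Ber}.
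\begin{enumerate}[(i)]
\item A tangent vector $v$ at $x$ is determined by its class $[v]\in H^1(\Q,\End\rho_x)$.
\item The Frobenius eigenline of eigenvalue $U_p(x)$ in $D_{\mathrm{cris}}(\rho_x)$ lifts to the deformation defined by $v$.
\item If $\rho_f$ splits at $p$, then $d\kappa(v)=0$ for every $v$.
\end{enumerate}
The lower left entry of $[v]$ is a class in $H^1(G_p,L(\psi^{-1}))$. Its restriction to $H$ is $c_v$, and we denote it by $c_v$ as well.

\begin{proposition}\label{prop:derivative}
We have $d\kappa(v)=\pm\langle\log b,\exp^*c_v\rangle$. Moreover $c_v\ne0$ if $v\ne0$.
\end{proposition}

\begin{proof}
Let $d_1\in D_\dR(\rho_x)$ span the line coming from $Lz_1$, and let $d_2$ span the eigenline in (ii). The Hodge line is spanned by a vector $d_2+\lambda d_1$. The logarithm of an extension is the difference of its Hodge and Frobenius splittings. So $\log b=\pm\lambda$ in these bases.

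Put $A=\exp^*[v]\in\mathrm{Fil}^0\End D_\dR(\rho_x)$. By Kato's formula \cite[Prop.~II.5]{Brg}, the class $[v]$ becomes $A\log\chi_p$ over $B_\dR$. So a vector lifts to $D_\dR$ of the deformation exactly when $A$ kills it, and (ii) gives $Ad_2=0$. Write $Ad_1=\mu d_1+\mu'd_2$. By functoriality $\mu'=\exp^*c_v$. Considering the determinant gives $\mu=\operatorname{tr}A=\pm d\kappa(v)$.

Since $A$ preserves the Hodge line, $\lambda(\mu-\lambda\mu')=0$. If $\lambda=0$, then $\mu=0$ by (iii). In both cases $\mu=\lambda\mu'$, which is the formula.

If $c_v=0$, then $A=0$, so $[v]$ is de Rham at $p$. The local components of $f$ are generic, so $[v]$ lies in $H^1_f(\Q,\End\rho_f)$ \cite[\S1]{NT}. By \cite[\S5]{NT}, this group vanishes unless $f$ has CM by a subfield of $\Q(\mu_{p^\infty})$. That case does not occur, because $p$ splits in the CM field of an ordinary form of weight at least two. Hence $v=0$ by (i).
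\end{proof}

In particular the tangent space at $x$ is a line. Since $\psi\ne1$, restriction to $H$ is injective on $H^1(G_p,L(\psi^{-1}))$. So primitive vectors exist and are unique up to $\cO^\times$. For a cocycle $c$, write $\mathfrak i(c)$ for the fractional ideal generated by $c(H)$.

\begin{proposition}\label{prop:valuation}
For every tangent vector $v$ at $x$, we have $\fe_f\,d\kappa(v)=\mathfrak i(b)\,\mathfrak i(c_v)$.
\end{proposition}

\begin{proof}
Let $\delta$ be $\psi$ or $\psi^{-1}$. Write
\[
\delta=\chi_p\,\eta(\chi_p)\unr(u),\qquad \eta(a)=a^{-1-j}\eta_0(a),
\]
where $\eta_0$ has finite order and conductor $p^r$. Thus $j=1-k$ for $\psi$, and $j=k-1$ for $\psi^{-1}$.

Up to a scalar, a class $c\in H^1(G_p,L(\delta))$ is obtained by twisting and corestriction from a norm compatible system of units in $K^0_\infty$, with coefficients in $\cO$ and fixed by $u\sigma$. Let $g$ be the Coleman series of this system. Perrin-Riou's regulator of $c$ is
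\[
R(c)=\int\eta^{-1}d\nu_g\in(W\otimes L)^{u\sigma=1}.
\]
Modulo $p^n$, and for large $m$, the restriction of $c$ to $H$ is the Kummer class $\sum_t\eta(t)\gamma_t\ev_m(g)$. By Lemma \ref{lem:L},
\[
\cL(c|_H)(a)=\eta(a)R(c).
\]
So $c|_H$ vanishes modulo $\varpi^i$ if and only if $(\sigma-1)R(c)$ and all the $(\eta(a)-1)R(c)$ do. The elements $u-1$ and $\eta(a)-1$ generate $\fa(\delta)$. Hence, as fractional ideals of $W\otimes\cO$,
\begin{equation}\label{eq:ideal}
\mathfrak i(c)=\fa(\delta)R(c).
\end{equation}

We now use the explicit reciprocity law. It is due to Perrin-Riou \cite{PR} and Cherbonnier--Colmez \cite{CC}; see \cite[\S II]{Brg} for the formulas and \cite[\S8.2]{KLZ} for this form of them. Up to units and the period of the Tate twist,
\[
R(c)=\begin{cases}E(\delta)\,j!\,\exp^*c&\text{if }j>0,\\[2pt] E(\delta)\,\log c\,/\,(-j-1)!&\text{if }j<0,\end{cases}
\qquad
E(\delta)=\begin{cases}\dfrac{1-p^ju^{-1}}{1-p^{-1-j}u}&\text{if }r=0,\\[8pt] p^{r(1+j)}/G(\eta_0)&\text{if }r>0,\end{cases}
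\]
where $G(\eta_0)$ is the Gauss sum. The periods cancel in the product of the formulas for $b$ and $c_v$. So Proposition \ref{prop:derivative} gives, up to a unit,
\[
R(b)R(c_v)=(k-1)\,E(\psi)E(\psi^{-1})\,d\kappa(v).
\]
If $r>0$, then $E(\psi)E(\psi^{-1})=\pm p^r$. If $r=0$, it is a unit times $p/(1-p^{k-2}\epsilon^p(p)\alpha^{-2})$. This denominator is a unit for $k>2$, and it generates $\fa(\psi)$ for $k=2$. Together with \eqref{eq:ideal}, this proves the proposition.
\end{proof}

We can now put the three steps together.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Each condition holds for $n=\infty$ if and only if it holds for all finite $n$. So let $n$ be finite. The group $H$ is the closure of the commutator subgroup of $G_p$, and it fixes $z_1$. Thus (a) says that $H$ fixes $z_2$ modulo $\varpi^n$, or equivalently that $\mathfrak i(b)\subset\varpi^n\cO$. By Proposition \ref{prop:valuation} with $v$ primitive, this is equivalent to (c).

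An eigenspace is saturated, and so is $P_m$ in $M_m$. Hence $T_f/\varpi^n$ embeds in $\varinjlim M_m\otimes\cO/\varpi^n$. Write $\cO/\varpi^n$ as a direct sum of cyclic groups, and apply Theorem \ref{thm:torsion} to each component of $z_2$. We find that (a) holds if and only if $F_{z_2}^*$ lies in $\bV_W\otimes\cO/\varpi^n$. By Proposition \ref{prop:unit}, $F_{z_2}^*=\omega f^*$ with $\omega$ a unit. Since $W$ is faithfully flat over $\Z_p$, this condition is (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:radius}]
Put $X=(s-k)/\lambda$. Along the section, the Galois pseudorepresentation takes values in $\cO\langle X\rangle$ and is constant modulo $\varpi$. It is residually absolutely irreducible, so it comes from a representation over $\cO\langle X\rangle$. The fibre at $X=0$ is a twist of $T_f$. The vector $v=\partial/\partial X$ therefore has $\mathfrak i(c_v)\subset\cO$, and $d\kappa(v)=\lambda$. Since $\mathfrak i(b)=\varpi^{n(f)}\cO$, Proposition \ref{prop:valuation} gives the result.
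\end{proof}

\begin{remark}\label{rem:weight}
Suppose that (b) holds. The operator $1-\epsilon^p(p)\alpha^{-1}V$ takes $f^*$ to $f_\alpha^\flat$, and its kernel consists of constants. The twist $f_\alpha^\flat$ is an eigenform of weight $2-k$ and nebentypus $\epsilon_p^{-1}\epsilon^p$. So $f^*$ is such an eigenform modulo constants.

If $n=\infty$, or if $T_f/\varpi$ is absolutely irreducible, no constants intervene. In these cases some $T_\ell$ separates the eigenvalues of $f^*$ from those of the constants, so $f^*$ plus a suitable constant is an eigenform. That constant is zero, because the eigenvalues are not Eisenstein. For $n=\infty$, the form $f^*$ is ordinary and hence overconvergent, and $\theta^{k-1}f^*=\tilde f$. Thus it is the companion form of \cite{BE}, and it defines the companion point of \cite{Ber}.
\end{remark}

\end{document}
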